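# The K(π,1) theorem for double affine and extended Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that van der Lek's regular orbit space is aspherical for every symmetrizable generalized Cartan matrix. For affine matrices this solves the K(π,1) problem for double affine (elliptic) Artin groups and for elliptic root arrangements. The proof is a Morse theory built from coherent sheaves on a configuration of (−2)-curves.

## 1. Introduction

Let $A$ be a symmetrizable generalized Cartan matrix indexed by a finite set $I$. Fix a real realization $\mathfrak h$, with linearly independent simple roots $\alpha_s\in\mathfrak h^*$ and linearly independent simple coroots $a_s\in\mathfrak h$. Let $W$ be the Weyl group, $\Lambda=\bigoplus\mathbb Za_s$, and $\Omega\subset\mathfrak h$ the interior of the Tits cone. Put
$$\mathcal X=\{(x,y)\in\mathfrak h\times\Omega:\ \text{no real root }\alpha\text{ has }\alpha(x)\in\mathbb Z\text{ and }\alpha(y)=0\}.$$
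The group $\widehat W=\Lambda\rtimes W$ acts freely and properly, with $W$ acting diagonally and $\Lambda$ translating $x$.

By van der Lek [vdL], the *extended Artin group* $G=\pi_1(\mathcal X/\widehat W)$ is generated by elements $T_s$ and a copy $\{X_\lambda\}$ of $\Lambda$, subject to the braid relations of $W$ and
$$T_sX_\lambda=X_\lambda T_s\ \text{ if }\alpha_s(\lambda)=0,\qquad T_sX_\lambda T_s=X_{\lambda+a_s}\ \text{ if }\alpha_s(\lambda)=-1.\tag{1}$$
For affine $A$ these are Cherednik's double affine Artin groups, whose group algebras have the double affine Hecke algebras as quotients. Ion [I] used this topological description to prove the duality theorem for those algebras. (His convention interchanges roots and coroots.) We determine the remaining homotopy groups of the space.

**Theorem A.** *For every symmetrizable $A$, the universal cover of $\mathcal X$ is contractible. Thus $\mathcal X/\widehat W$ is a $K(G,1)$, and $G$ is torsion-free.*

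For untwisted affine $A$, the space $\mathcal X$ is homotopy equivalent to the complement in $\mathbb C^n$ of the hyperplanes $\alpha(z)\in\mathbb Z+i\mathbb Z$, where $\alpha$ runs over the finite root system (compare [I, §3]). This gives:

**Corollary.** *Let $\mathsf E$ be a complex elliptic curve and $Q^\vee$ the coroot lattice of a finite reduced root system. The complement in $\mathsf E\otimes Q^\vee$ of the kernels of the roots is aspherical.*

For the trees $T_{p,q,r}$ with $1/p+1/q+1/r\le1$, the space $\mathcal X/\widehat W$ is Looijenga's model for the discriminant complement of a simple elliptic or cusp hypersurface singularity [Lo1, Lo2]; see also [vdL] and [Al, §8]. Through that identification, Theorem A gives the asphericity of these discriminant complements.

Section 3 constructs a complex surface $Y$ and an action of $G$ on its derived category by spherical twists and line bundles. The proof of Theorem A also gives:

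**Theorem B.** *This action is faithful.*

### Previous results

For $A$ of finite type, Theorem A is the K(π,1) theorem for affine Artin groups, due to Paolini and Salvetti [PS]. We use their theorem.

For affine $A$, asphericity was known in the cases that admit Fadell–Neuwirth fibrations, such as $\widetilde A_n$. Allcock [Al] deduced the elliptic and cusp cases from a conjecture that certain branched covers are CAT(0). That conjecture is known in complex dimension two [PP]. To my knowledge the general case was open, including $\widetilde E_6,\widetilde E_7,\widetilde E_8$. Saito [Sa] has constructed second homotopy classes with a view to elliptic discriminant complements. Theorem A shows that all such classes in $\mathcal X/\widehat W$ vanish.

A recent preprint of OpenAI [O] proves the K(π,1) conjecture for ordinary Artin groups. It treats the space defined by $\alpha(x)=0$ in place of $\alpha(x)\in\mathbb Z$, and does not cover $\mathcal X$. That space is a homotopy retract of $\mathcal X$ (shrink $x$), so Theorem A recovers its asphericity for symmetrizable $A$.

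### Method

We use no result of [O], but we share its strategy. We run Morse theory in the style of [BB] on a coset complex, with heights given by the top cohomology of a framed object, and we control descending directions by classes of subobjects. Polytopes of subobject classes appear in [BKT]. Lemma 4.2 adapts an argument of Brav and Thomas [BT], and the system of hearts is that of Bridgeland [B2].

The new difficulty is that the local groups of the coset complex are affine Artin groups, in which downward paths need not terminate. The key observation is Lemma 5.3: where there is no descending direction, the top cohomology sheaf contains exceptional curves, and this forces termination. We then apply Morse theory twice, first to the affine Artin groups and then to $G$.

## 2. Topological preliminaries

"Equivalence" and "contractible" refer to weak homotopy type, and cell complexes carry the weak topology. We use two standard principles.

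* **McCord's theorem** [Mc, Theorem 6]. Suppose the target of a map has an open cover in which pairwise intersections are unions of members. If the map is an equivalence over each member, it is an equivalence.
* **Absorption.** An open inclusion $U'\subset U$ is an equivalence if some semiflow on $U$ preserves $U'$ and carries every compact set into $U'$.

### 2.1. A Morse lemma

Let $\mathcal U$ be a complex whose closed cells are embedded convex polyhedra, of finitely many shapes and containing no lines. Let $f\ge0$ be continuous and affine on cells, with vertex values in $\frac1d\mathbb Z$ for some $d$. Write $df_p$ for its derivative on the tangent cone at $p$. Call $p$ a *local minimum* if $df_p\ge0$, and let $\operatorname{Min}f$ be the set of local minima.

**Lemma 2.1.** *Suppose that for every $p$:*

* **(M1)** *the set $\{df_p<0\}$ is empty or contractible;*
* **(M2)** *if $df_p$ has a local minimum on the tangent cone, then $df_p\ge0$.*

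*Then $\operatorname{Min}f$ is a subcomplex on which $f$ is locally constant, and $\operatorname{Min}f\to\mathcal U$ is an equivalence.*

*Proof.* The set $\operatorname{Min}f$ is a union of open cells on each of which $f$ is constant. It is closed by (M2). Its part $\operatorname{Min}_m$ at height $m$ is therefore open and closed in $\{f\le m\}$.

Cover $\{f\le m\}\setminus\operatorname{Min}_m$ by its intersections with small balls about its points. These are star-shaped. Each meets $\{f<m\}$ in a contractible set: the intersection is star-shaped if the centre has height less than $m$, and otherwise (M1) and absorption apply. By McCord's theorem, $\{f<m\}\sqcup\operatorname{Min}_m\to\{f\le m\}$ is an equivalence.

If $m'<m$ are consecutive vertex values, then $\{f\le m'\}$ and $\{f<m\}$ meet the same closed cells, in convex sets. Their inclusion is thus an equivalence, by gluing over finite subcomplexes. Induct over the vertex values. ∎

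### 2.2. Alcoves and sheets

Consider the arrangement of a finite or affine Weyl group, possibly reducible, in a Euclidean space $V$. Let $\mathcal Z\subset V\times V$ be its complexified complement, with coordinates $(x,y)$, and let $\widetilde{\mathcal Z}$ be the universal cover.

* An *alcove* is a lift of (a chamber of the arrangement) $\times\,V$.
* A *sheet* is a lift of $V\,\times$ (a chamber of the associated linear arrangement).

Let $t$ be a wall of an alcove $b$, with inward normal $n_t$. Crossing $t$ with $(y,n_t)<0$ leads to the *upper neighbour* of $b$. Crossing it with $(y,n_t)>0$ leads to the *lower neighbour*. So moving $x$ in the direction $y$ goes up. This generates a partial order on alcoves. Downward paths from $b$ are positive words, and the endpoint depends only on the element of the Artin monoid. Minimal galleries correspond to reduced words.

**Localization.** Restrict $x$, or $y$, to the open star of a face. The resulting subset of $\mathcal Z$ is equivalent to the complement of the subarrangement that it meets. This equivalence factors through $\mathcal Z$, so the subset is $\pi_1$-injective. Each component of its preimage is therefore an open part of the universal cover for that subarrangement.

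Localizing in $x$ identifies the alcoves around a face with the alcoves of a finite arrangement. We call such a set of alcoves a *spherical residue*. Glue closed chambers of $V$, one for each alcove, along faces according to these residues. This gives the Deligne complex $\Delta$ and a map $\widetilde{\mathcal Z}\to\Delta$ recording $x$.

Localizing in $y$, glue closed linear chambers, one for each sheet, in the same way. This gives a cone $\mathcal C$ and a map $q:\widetilde{\mathcal Z}\to\mathcal C$ recording $y$.

**The Salvetti complex.** The Salvetti complex of $\widetilde{\mathcal Z}$ has a cell $e(b,T)$ for each alcove $b$ and each set $T$ of its walls generating a finite group. This cell is a convex polytope. Its vertices are the alcoves reached from $b$ by minimal downward galleries with types in $T$.

We recall the associated open cover [Pa, §3]. Let $\omega(F)$ be the open barycentric star of the face $F$ of $b$ cut out by $T$. For $e=e(b,T)$, let $U_e$ be the lift meeting $b$ of
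$$\omega(F)\times\{y:(y,n_t)>0\text{ for }t\in T\}.\tag{2}$$
A family of these sets meets exactly when the cells form a chain. The intersection is then a contractible set times the cone in (2) of the largest cell.

For a set $\mathcal H$ of alcoves, let $\operatorname{Sal}(\mathcal H)$ consist of the cells with all vertices in $\mathcal H$. Let $O(\mathcal H)$ be the union of the corresponding $U_e$. It is the set of points having a neighbourhood that meets only alcoves of $\mathcal H$. The nerve theorem gives $O(\mathcal H)\simeq\operatorname{Sal}(\mathcal H)$, and we call $\mathcal H$ *contractible* if these spaces are. Let $\Delta(\mathcal H)\subset\Delta$ be the union of the closed chambers of $\mathcal H$, and put $\mathcal C(\mathcal H)=\bigcup_{b\in\mathcal H}q(b)$.

Let $u\in\mathcal C$ lie over $\lambda\in V$. Localization at $u$ keeps the hyperplanes parallel to $\lambda$. Each alcove $b$ with $u\in q(b)$ determines an alcove of the localization. Let $\mathcal H^u$ be the set of alcoves obtained in this way from $\mathcal H$.

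**Lemma 2.2.** *Let $\mathcal H$ be upward closed.*

1. *If $\mathcal H\cap R$ is empty or contractible for every spherical residue $R$, then $O(\mathcal H)\to\Delta(\mathcal H)$ is an equivalence.*
2. *Suppose every $\mathcal H^u$ is empty or contractible. Let $\mu$ be continuous on $\mathcal C(\mathcal H)$ and linear on cells. Then $q:O(\mathcal H)\cap\{\mu q<0\}\to\{\mu<0\}$ is an equivalence.*

*Proof.* (1) The preimage of a small ball is equivalent to the set $O(\mathcal H\cap R)$ of the finite arrangement at its centre. Apply McCord's theorem.

(2) Use the star-shaped sets $N\cap\{\mu<0\}$, where $N$ is a small ball about a point $u$ with $\mu(u)<0$. Contracting $y$ towards $\lambda$ preserves $O(\mathcal H)$. By absorption, the preimage of such a set is equivalent to $O(\mathcal H)\cap q^{-1}N$.

The flow $x\mapsto x+\tau\lambda$ on $q^{-1}N$ goes up, so it preserves $O(\mathcal H)$. Within an alcove of the localization, a segment from a fixed point to a far translate of a given compact set also goes up. Hence the flow absorbs $O(\mathcal H^u)\cap q^{-1}N$ into $O(\mathcal H)\cap q^{-1}N$. The former set is equivalent to $O(\mathcal H^u)$, which is contractible. ∎

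### 2.3. A polyhedral model of $\widetilde{\mathcal X}$

Call $J\subset I$ *spherical* if $W_J$ is finite. Let $\Lambda_J$ and $V_J$ be the integral and real spans of the $a_s$, $s\in J$. Let $\mathcal X_J$ be the space $\mathcal Z$ of the affine Weyl group $\Lambda_J\rtimes W_J$ acting on $V_J$. By [PS], $\widetilde{\mathcal X}_J$ is contractible.

Fix a lift $\Sigma_0\subset\widetilde{\mathcal X}$ of $\mathfrak h\,\times$ (the open fundamental chamber). Restrict $y$ to the star of the face of type $J$, and take the component containing $\Sigma_0$. By localization it is an open subset of $\widetilde{\mathcal X}_J\times(\text{a vector space})$, and it is contractible. Let $G_J$ be its stabilizer.

Let $B_J\subset G_J$ be the preimage of $\Lambda_J\rtimes W_J$. It acts on $\widetilde{\mathcal X}_J$, simply transitively on alcoves and transitively on sheets. We have $G_J=B_J\cdot\{X_\lambda\}$, and $B_K\subset B_J$ for $K\subset J$.

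Let $c_J$ be the lift of the fundamental alcove that meets $\Sigma_0$. The group $B_J$ is generated by the elements $T_t$ carrying $c_J$ to its upper neighbour across a wall $t$. We normalize (1) so that $X_\lambda$ translates $\Sigma_0$ by $\lambda$ and $T_s$ belongs to the wall $\alpha_s=0$. For $J=\{s\}$, the generator $T_s'$ of the wall $\alpha_s=1$ satisfies
$$T_s'T_s=X_{a_s}.\tag{3}$$

Choose $\varrho\in\mathfrak h$ with all $\alpha_s(\varrho)=1$, and put
$$P=\Big\{y=\varrho-\sum_s t_sa_s:\ t_s\ge0,\ \alpha_s(y)\ge0\text{ for all }s\Big\},\qquad J(y)=\{s:\alpha_s(y)=0\}.$$
For $s\in J(y)$ we have $t_s>0$ and $\sum_{r\in J(y)}t_r\alpha_s(a_r)\ge1$. So $J(y)$ is spherical [K, Theorem 4.3]. Every spherical $J$ occurs, with $(t_s)$ supported on $J$. Define
$$\mathcal T=(G\times P)/\!\sim,\qquad (g,y)\sim(gh,y)\ \text{ for }h\in G_{J(y)}.$$
Both $\mathcal T$ and $\widetilde{\mathcal X}$ map to the poset of pairs $(J,gG_J)$. The preimages of its principal lower sets are open. They are star-shaped in $\mathcal T$, and they are the contractible components above in $\widetilde{\mathcal X}$. McCord's theorem gives
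$$\widetilde{\mathcal X}\simeq\mathcal T.\tag{4}$$

## 3. The surface and its hearts

By [Lu, Proposition 14.1.2], $A$ is a folding of a finite graph without loops. That is, the graph has an automorphism with orbit set $I$ and no edges inside an orbit, and its Cartan form satisfies $\alpha_r(a_s)=\sum_{i\in s}(i,j)$ for $j\in r$.

Plumb disc bundles in $T^*\mathbb P^1$ to obtain a complex surface $Y$ containing $(-2)$-curves $C_i$ with this dual graph. Include also pairwise disjoint curves $C_i'$, where $C'_i$ meets $C_i$ once and meets no other $C_j$. Put $C'=\bigcup C_i'$.

Write $(\ ,\ )$ for **minus** the intersection form, and identify $a_s$ with $\sum_{i\in s}C_i$. Then $\alpha_s(v)=(v,C_i)$ for $v\in\Lambda\otimes\mathbb R$ and $i\in s$.

Let $D$ be the derived category of bounded complexes with coherent cohomology supported on $C'\cup\bigcup C_i$. Write $D^{\le0}$ and $H^k$ for its standard t-structure. Let $[F]$ be the alternating sum of the one-dimensional support cycles of the sheaves $H^k(F)$.

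For spherical $J$, the curves in the orbits of $J$ form an ADE configuration. We call them the *$J$-curves*, and write $\pi_J:Y\to Y_J$ for their contraction. Near each connected component, $Y$ is the minimal resolution of a Kleinian singularity. The facts quoted below are local near such configurations, so the algebraic references apply even though $Y$ is analytic. For $S$ supported on the $J$-curves,
$$\operatorname{Hom}(S,F)\cong\operatorname{Hom}(F,S[2])^*,\qquad\chi(S,F)=([S],[F]).\tag{5}$$

The spherical twists $\mathsf T_S(F)=\operatorname{Cone}(R\!\operatorname{Hom}(S,F)\otimes S\to F)$ in the sheaves $\mathcal O_{C_i}(-1)$ satisfy the braid relations of the graph [ST]. Moreover [IU, Lemma 4.15],
$$\mathsf T_{\mathcal O_{C_i}(-2)}\mathsf T_{\mathcal O_{C_i}(-1)}\cong\mathcal O(C_i)\otimes-.\tag{6}$$
Hence $G$ acts on $D$, up to isomorphism of functors, by
$$T_s\mapsto\prod_{i\in s}\mathsf T_{\mathcal O_{C_i}(-1)},\qquad X_\lambda\mapsto\mathcal O(\lambda)\otimes-.$$
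Indeed, (1) follows from (6). The two sides of a braid relation of $W$ unfold to reduced words for the same longest element.

For $x\in V_J$ put
$$p_x(F)=\chi(Y,F)+(x,[F]).$$
Checking on the $T_s$ and $X_\lambda$ gives $p_{gx}(gF)=p_x(F)$ for $g\in B_J$.

We use the perverse t-structure of [B1] and [VdB, §3], whose aisle is
$$D_J^{\le0}=\{F\in D^{\le0}:R^1\pi_{J*}H^0(F)=0\}.$$
Its heart is a tilt of the standard heart, and agrees with it off the $J$-curves. Locally on $Y_J$ it consists of finite modules over a noetherian algebra. The subobjects of a given object that are supported on the $J$-curves therefore have bounded length.

The simple objects supported on the $J$-curves are spherical. They are the $\mathcal O_{C_i}(-1)$ and the $\omega_Z[1]$, where $Z$ runs over the fundamental cycles of the connected components. Their functions $p_x$ are $\alpha_s(x)$ and $1-(x,Z)$, which define the walls of $c_J$. We say that a simple object is *attached* to the wall where its function vanishes. Distinct simples attached to one wall have disjoint supports.

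**Lemma 3.1.** *For every wall $t$ of $c_J$, the element $T_t$ acts as the product of the twists in the simples attached to $t$.*

*Proof.* Only the walls $(x,Z)=1$ need an argument. Lower the highest root $Z$ to a simple root $C_j$, with $j\in s$, by simple reflections of $W_J$ that decrease height. This writes $Z=wC_j$. The word for $w$ is reduced, since all the roots it successively crosses pair positively with $Z$. Let $T_w$ be its positive lift.

The sheet $T_w\Sigma_0$ meets $c_J$. So $T_w^{-1}c_J$ meets $\Sigma_0$, and its wall of type $t$ is $\alpha_s=1$. Thus $T_t=T_wT_s'T_w^{-1}$. By (3) and (6), $T_s'$ acts as $\prod_{i\in s}\mathsf T_{\omega_{C_i}}$.

If $Z'$ is an effective exceptional cycle and $Z'\cdot C_i=1$, then $R\!\operatorname{Hom}(\mathcal O_{C_i}(-1),\omega_{Z'})=\mathbb C[-1]$. The nonsplit sequence
$$0\to\omega_{Z'}\to\omega_{Z'+C_i}\to\mathcal O_{C_i}(-1)\to0$$
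shows that the twist takes $\omega_{Z'}$ to $\omega_{Z'+C_i}$. Hence $T_w\omega_{C_j}=\omega_Z$, and likewise for the other curves of $s$. Conjugating the twists proves the lemma. ∎

For an alcove $b=gc_J$ with $g\in B_J$, transport this structure by $g$. We obtain an aisle $D_b^{\le0}$, a heart $\mathcal A_b$, cohomology functors $H^k_b$, and simples attached to the walls of $b$. We normalize the inward normal of a wall as $n_t=\sum[S]$, summed over its attached simples.

**Crossing a wall is a tilt.** Let $\mathcal S\subset\mathcal A_b$ consist of the direct sums of simples attached to $t$. Let $\mathcal S^\perp\subset\mathcal A_b$ consist of the objects receiving no nonzero map from $\mathcal S$. The upper neighbour $b^+$ across $t$ has
$$\mathcal A_{b^+}=\langle\mathcal S^\perp,\mathcal S[-1]\rangle,\tag{7}$$
and its simples attached to that wall are the $S[-1]$.

It suffices to check this for one twist. We have $\mathsf T_SS=S[-1]$. If $M\in\mathcal A_b$ and $\operatorname{Hom}(M,S)=0$, then (5) and the defining triangle give $\mathsf T_SM\in\mathcal A_b$. Also $\operatorname{Hom}(S,\mathsf T_SM)=\operatorname{Hom}(S[1],M)=0$. Such objects $M$, together with $S$, generate $\mathcal A_b$ under extensions. So one bounded heart is contained in the other, and they are equal.

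**Lemma 3.2.** *Let $K\subset J$. Let $\lambda\in\Lambda_J$ have $\alpha_s(\lambda)=0$ for $s\in K$ and $\alpha_s(\lambda)>0$ for $s\in J\setminus K$. The aisle of the alcove $X_{n\lambda}c_J$ is contained in $D_K^{\le0}$. It contains any given object of $D_K^{\le0}$ for all large $n$.*

*Proof.* The bundle $\mathcal O(-\lambda)$ descends to $Y_K$ and is ample over $Y_J$. Let $F$ be a sheaf. By the Leray sequence, vanishing of $R^1\pi_{J*}(F(-n\lambda))$ implies vanishing of the finite-length sheaf $R^1\pi_{K*}F$. The converse holds for large $n$ by Serre vanishing. ∎

## 4. Descents

Call $E\in D$ *generating* if the thick subcategory it generates contains all objects supported on $\bigcup C_i$. Shifts and $G$-translates of generating objects are generating. **Throughout Sections 4–6, $E$ is generating.** Put
$$\mathcal H=\mathcal H_J(E)=\{b:E\in D_b^{\le0}\},\qquad M_b=H_b^0(E).$$
By (7), $\mathcal H$ is upward closed, and for $b\in\mathcal H$,
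$$M_{b^+}=M_b/(\text{its largest subobject in }\mathcal S).\tag{8}$$
A wall of $b\in\mathcal H$ is a *descent* if the lower neighbour across it lies in $\mathcal H$. By (7), this means that $\operatorname{Hom}(E,S)=\operatorname{Hom}(M_b,S)$ vanishes for every attached simple $S$.

**Lemma 4.1.** *Suppose $b'$ is reached from $b$ by a minimal downward gallery.*

1. *We have $D_b^{\le-1}\subset D_{b'}^{\le0}\subset D_b^{\le0}$. Thus $\mathcal A_{b'}$ is a tilt of $\mathcal A_b$, with torsion-free class $\mathcal A_b\cap\mathcal A_{b'}[-1]$. A simple attached to a wall of $b'$ lies in $\mathcal A_b[1]$ if the wall separates $b$ from $b'$, and in $\mathcal A_b$ otherwise.*
2. *If $b\in\mathcal H$ and all types in the gallery are descents of $b$, then $b'\in\mathcal H$.*

*Proof.* Induct on the length. A simple object of a tilt lies in $\mathcal A_b$ or in $\mathcal A_b[1]$, and the sign of $p_x$ on $b$ decides which. The next wall to be crossed does not separate $b$ from $b'$. Its simples $S$ therefore lie in $\mathcal A_b$, so $\operatorname{Hom}(D_b^{\le-1},S)=0$. This gives (1).

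In (2), the composition factors of $S$ in $\mathcal A_b$ are attached to descents of $b$. Hence $\operatorname{Hom}(E,S)=0$. ∎

**Lemma 4.2.** *Suppose $\mathcal H$ contains an infinite downward path. Then some alcove above or equal to a member of the path is the start of infinitely many minimal downward galleries in $\mathcal H$. Only the types occurring in the path are needed.*

*Proof.* Let the path start at $b_0$. Let $\mathcal P$ be the set of left divisors of its initial segments in the Artin monoid. This set is infinite and directed. Each of its elements leads from $b_0$ to an alcove above or equal to a member of the path.

If $\mathcal P$ has infinitely many reduced elements, we are done. Otherwise it has a greatest reduced element $w_1\ne1$, because every element of the monoid has a greatest reduced left divisor [Mi]. Go down along $w_1$ to $b_1$, and repeat with $\{m:w_1m\in\mathcal P\}$.

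Suppose this never stops. By maximality of $w_j$, every wall of $b_j$ separating it from $b_{j+1}$ also separates it from $b_{j-1}$. Let $F$ be the sum of the attached simples of $b_0$. By Lemma 4.1, $F[j]\in D_{b_j}^{\le0}$.

We claim that $\operatorname{Hom}(F[j],S)\neq0$ whenever $S$ is attached to a wall of $b_j$ separating it from $b_{j-1}$. The object $S[-1]$ lies in the torsion-free class of $\mathcal A_{b_{j-1}}$, and so does a simple subobject $S'\subset S[-1]$. Hence the wall of $S'$ separates $b_{j-1}$ from $b_j$. So $\operatorname{Hom}(F[j-1],S')\ne0$, trivially for $j=1$ and by induction otherwise. The functor $\operatorname{Hom}(F[j-1],-)$ is left exact on $\mathcal A_{b_{j-1}}$, and the claim follows.

But $F$ is in the thick subcategory generated by $E$. So there is $k$ with $F\in D_b^{\le k}$ for all $b\in\mathcal H$. This contradicts the claim for $j>k$. ∎

**Lemma 4.3.** *Let $\mathcal H'$ be downward closed in $\mathcal H$. Suppose $\mathcal H\setminus\mathcal H'$ contains no infinite downward path, and the descents of each of its elements generate a finite group. Then*
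$$\operatorname{Sal}(\mathcal H)\simeq\operatorname{Sal}(\mathcal H')\sqcup\{b\in\mathcal H\setminus\mathcal H':b\text{ has no descent}\}.$$
*The same holds within a residue of any set of types.*

*Proof.* Add the alcoves of $\mathcal H\setminus\mathcal H'$ in a well-order extending their partial order. Let $T$ be the descent set of $b$. By Lemma 4.1(2), adding $b$ attaches the polytope $e(b,T)$ along the union of its faces not containing $b$. This union is contractible unless $T$ is empty. ∎

**Corollary 4.4.** *If $R$ is a spherical residue and $\mathcal H\cap R\neq\emptyset$, then $\mathcal H\cap R$ is contractible, contains no infinite downward path, and has a least element.*

*Proof.* Lemma 4.2 excludes infinite paths. Any two alcoves of $R$ have a common upper bound, since a spherical Artin group is a group of fractions [D]. So $\operatorname{Sal}(\mathcal H\cap R)$ is connected. Apply Lemma 4.3 with $\mathcal H'=\emptyset$. ∎

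## 5. Descending cones

We treat two cases together. In the *finite case*, $R$ is a spherical residue of $\widetilde{\mathcal X}_J$. In the *affine case*, $R$ is the set of all its alcoves. In this section $\mathcal H$ denotes $\mathcal H_J(E)\cap R$, which we assume nonempty. Walls, sheets and the cone $\mathcal C$ refer to the arrangement of $R$, in the span $V_R$ of its normals.

Let $D_R$ be the thick subcategory generated by the simples attached to these walls. It does not depend on $b\in R$. For $b\in\mathcal H$ and $y\in V_R$ put
$$\mu_b(y)=\max\{(y,[M_b/M']):\ M'\subset M_b\text{ in }\mathcal A_b,\ M'\in D_R\}.$$
Only finitely many classes occur, so $\mu_b$ is convex and piecewise linear. Let
$$\mathcal H^-=\{b\in\mathcal H:\mu_b\text{ takes a negative value}\}.$$

**Lemma 5.1.** *Let $t$ be a descent of $b$, with lower neighbour $b'$ and inward normal $n_t$ at $b$.*

1. *We have $\mu_b=\mu_{b'}$ on the half-space $(y,n_t)\ge0$.*
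2. *On the half-space $(y,n_t)\le0$, the function $\mu_b$ is nonincreasing in the direction $n_t$.*
3. *If $b\in\mathcal H^-$, there is $y$ with $\mu_b(y)<0$ and $(y,n_r)\ge0$ for all descents $r$ of $b$. In particular $\mathcal H^-$ is downward closed in $\mathcal H$.*

*Proof.* (1) Let $\mathcal S\subset\mathcal A_{b'}$ be as in (7). Then $(y,[S])\le0$ for $S\in\mathcal S$. In computing $\mu_{b'}(y)$ we may divide a quotient by its largest subobject in $\mathcal S$. In computing $\mu_b(y)$ we may replace $M'$ by the kernel of its largest quotient in $\mathcal S[-1]$. Neither change lowers the value. By (8), both maxima are then taken over the exact sequences $0\to M'\to M_b\to N\to0$ with all terms in $\mathcal S^\perp$ and $M'\in D_R$. These sequences are the same in both hearts.

(2) Let $(y,n_t)<0$, let $N$ be a maximizing quotient, and let $S\in\mathcal A_b$ be attached to $t$. Maximality gives $\operatorname{Hom}(S,N)=0$. Since $t$ is a descent, $\operatorname{Hom}(N,S)=0$. By (5),
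$$(n_t,[N])=-\sum_S\dim\operatorname{Ext}^1(S,N)\le0.$$

(3) Take the point of least norm in $\{\mu_b\le-1\}$. By (2) it satisfies the stated inequalities. The last assertion follows from (1). ∎

**Lemma 5.2.** *There is a continuous function $\mu$ on $\mathcal C(\mathcal H)$, linear on cells, with $\mu(q(x,y))=\mu_b(y)$ on each alcove $b\in\mathcal H$. It is described as follows.*

1. *In the finite case, $\mathcal C(\mathcal H)$ is the normal cone in $\Delta(\mathcal H)$ to the face of $R$. On the cone of directions pointing into $b$, we have $\mu(y)=(y,[M_b])$.*
2. *In the affine case, $\mathcal C(\mathcal H)$ consists of the chambers of the sheets $g\Sigma_0$, $g\in B_J$, with $g^{-1}E\in D^{\le0}$. For dominant $y$, we have $\mu(gy)=(y,[H^0(g^{-1}E)])$.*

*Proof.* By Lemma 5.1(1), $\mu_b(y)$ does not change when $b$ moves up within the sheet of $(x,y)$.

(1) Each sheet meets a highest alcove $b$, the one into which its $y$ points. The quarter turn $x+iy\mapsto i(x+iy)$, lifted along the rotation, carries $b$ to that sheet. This identifies the cones. For such $y$, the subobject $M'=0$ is optimal. The formulas agree on common faces by (8) and Corollary 4.4.

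(2) By translating $E$ we may take $g=1$. Every alcove meeting $\Sigma_0$ lies below $X_{n\lambda}c_J$ for $\lambda$ strictly dominant and $n$ large. Lemma 3.2 with $K=\emptyset$ gives the first assertion.

For the formula, we may then assume $b=c_J$. The sheaf $H^0(E)=H^0(M_b)$ is the quotient of $M_b$ by $H^{-1}(M_b)[1]\in D_R$. The class of any other allowed quotient is $[H^0(E)]$ minus an effective sum of $J$-curves. So $H^0(E)$ is optimal for dominant $y$. The formulas agree on a face of type $K$, since $G_K$ changes the cycle only along $K$-curves. ∎

These descriptions have a consequence that we use below. At $u\ne0$, the tangent cone of $\mathcal C(\mathcal H)$ is a vector space times a cone of the same kind and of smaller rank. The derivative of $\mu$ is a linear function plus the function $\mu$ of that smaller cone.

We need the following hypothesis on all data of the case under consideration:

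$(*)$ $\mathcal H$ is contractible, and every $\mathcal H^u$ is empty or contractible.

In the finite case, $\mathcal H^u$ is identified with the intersection of $\mathcal H$ with a subresidue, by moving $x$ far in the direction of $u$. So $(*)$ holds by Corollary 4.4. In the affine case, Section 6 deduces $(*)$ from the finite case. We assume $(*)$ for the rest of this section.

**Factors.** In the affine case, split the arrangement into irreducible factors, so that $V_J=\bigoplus V_a$ and $b=(b_a)$. Off the $J$-curves, $E$ already has no positive cohomology. So $b\in\mathcal H$ exactly when $\operatorname{Hom}(E,S[-k])=0$ for all $k>0$ and all attached simples $S$. The simples of factor $a$ depend only on $b_a$. Hence $\mathcal H=\prod\mathcal H_a$, and each $\mathcal H_a$ is contractible.

Subobjects in $D_R$ split by support, so $\mu_b$ is the sum of its restrictions to the $V_a$. By Lemma 5.1(1) and connectedness, the restriction to $V_a$ depends only on $b_a$. Let $\mathcal H_a^-$ be the set of $b_a$ for which it takes a negative value. In the finite case, regard all of $R$ as one factor.

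**Lemma 5.3.** *Suppose $\mathcal H_a^-\ne\emptyset$, and put $\mathcal W=\mathcal H_a\setminus\mathcal H_a^-$. Then $\mathcal W$ contains no infinite downward path, every element of $\mathcal W$ has a descent, and $\mathcal H_a^-$ is contractible.*

*Proof.* We claim that an alcove $b$ with $b_a\in\mathcal W$ is the start of only finitely many minimal downward galleries in $\mathcal H$ within factor $a$.

Granting this, the descents of $b_a$ generate a finite group by Lemma 4.1(2). Since $\mathcal W$ is upward closed, Lemma 4.2 excludes infinite paths. Lemma 4.3 and the contractibility of $\mathcal H_a$ give the remaining assertions.

The claim is trivial in the finite case. Suppose it fails in the affine case.

*Step 1: a downward ray.* Choose a sequence of distinct endpoints along which each finite root is either bounded or tends to $\pm\infty$. Project a far endpoint to the common kernel of the bounded roots, and choose $-\lambda\in\Lambda_J\cap V_a$ in the same face of the linear arrangement. Then $\lambda\ne0$.

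For fixed $n$, the hyperplanes separating the chamber of $b$ from its translate by $-n\lambda$ also separate it from all far endpoints. So minimal galleries to those endpoints can be chosen through this translate. As $\mathcal H$ is upward closed, it contains the alcove $b_n$ reached by going down to the translate.

Choose a sheet meeting $b$ whose closed linear chamber contains $\lambda$. It meets all the $b_n$. After translating by $B_J$, it is $\Sigma_0$ and $\lambda$ is dominant. Choose $\lambda_0\in\Lambda_J$ with $X_{\lambda_0}c_J\ge b$. Then $X_{\lambda_0-n\lambda}c_J\in\mathcal H$, that is,
$$R^1\pi_{J*}\big(H^0(E)\otimes\mathcal O(n\lambda-\lambda_0)\big)=0\qquad\text{for all }n\ge0.\tag{9}$$

*Step 2: the support of $H^0(E)$.* Write $[H^0(E)]=\Gamma+\sum m_iC_i$, where the sum is over the $J$-curves and $\Gamma$ contains none of them. The effective cycle $\Gamma$ is unchanged when $E$ is translated by $B_J$. It must meet a curve of factor $a$. Otherwise Lemma 5.2(2) would give $\mathcal H_a^-=\emptyset$.

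Choose $s$ with $\alpha_s(\lambda)>0$, and let $\varpi\in V_a$ be its fundamental coweight. It has positive coefficients on all curves of the factor, so $(\varpi,\Gamma)<0$. Since $b_a\in\mathcal W$,
$$0\le\mu_b(\varpi)=(\varpi,\Gamma)+\sum_{i\in s}m_i.$$
So $m_i>0$ for some $i\in s$, and $H^0(E)$ surjects onto a line bundle on $C_i$. But $\mathcal O(\lambda)$ has negative degree on $C_i$, and $R^1\pi_{J*}$ is right exact. This contradicts (9). ∎

**Proposition 5.4.** *Assume $(*)$.*

1. *The set $\{\mu<0\}\subset\mathcal C(\mathcal H)$ is empty or contractible.*
2. *If $\mu$ has a local minimum on $\mathcal C(\mathcal H)$, then $\mu\ge0$.*

*Proof.* (1) By Lemma 2.2(2) we may consider $O(\mathcal H)\cap\{\mu q<0\}$. On $U_{e(b,T)}$ we have $\mu q=\mu_b(y)$, by Lemma 5.1(1). The inequality $\mu_b<0$ cuts a convex subset out of the cone in (2). By Lemma 5.1(3), this subset is nonempty exactly when $b\in\mathcal H^-$. The nerve theorem gives $\{\mu<0\}\simeq\operatorname{Sal}(\mathcal H^-)$.

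This complex is the union of the subcomplexes $\operatorname{Sal}(\mathcal H_a^-)\times\prod_{a'\ne a}\operatorname{Sal}(\mathcal H_{a'})$, over the factors with $\mathcal H_a^-\neq\emptyset$. By Lemma 5.3, these subcomplexes and all their intersections are contractible.

(2) Induct on the rank. By the remark after Lemma 5.2, the local minima form a closed subset of $\mathcal C(\mathcal H)\setminus\{0\}$. By homogeneity they have value $0$, and they form an open subset of $\{\mu=0\}$. So being a local minimum propagates along any path in $\{\mu=0\}\setminus\{0\}$.

Suppose that a local minimum exists and that $\mathcal H_a^-\neq\emptyset$ for some $a$. Consider the pairs $(b,y)$, $b\in\mathcal H$, that represent local minima. For each such pair $y\neq0$, and $\mu_b\ge0$ by convexity. Thus $b_a\in\mathcal W$. By Lemma 5.3 we can choose the pair with $b_a$ minimal, and $b$ has a descent $t$ in factor $a$.

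Every descent $r$ of $b$ in this factor has $(y,n_r)<0$. Otherwise the lower neighbour, with the same $y$, would represent the same point.

Move $y$ in the direction $n_t$ until $(y,n_t)=0$. By Lemma 5.1(2), $\mu_b$ stays zero. If the segment avoids the origin, its endpoint is a local minimum, which contradicts the preceding paragraph. So $y$ is a positive multiple of $-n_t$. Distinct inward normals have nonpositive inner product, so $t$ is the only descent of $b$ in factor $a$.

Put $M=M_b$, and let $S$ range over the simples attached to $t$. Let $N$ be the quotient of $M$ by its largest subobject that is a sum of these simples. Then $\operatorname{Hom}(S,N)=\operatorname{Hom}(N,S)=0$, and
$$\sum_S\dim\operatorname{Ext}^1(S,N)=(-n_t,[N])\le\mu_b(-n_t)=0.$$
By (5) the subobject splits off, and it vanishes because $t$ is a descent. Hence $R\!\operatorname{Hom}(S,M)=0$.

Let $b'$ be the lower neighbour across $t$. The inverse twists in the $S$ carry $\mathcal A_b$ to $\mathcal A_{b'}$ and fix $M$. By (8), $M_{b'}$ is the direct sum of $M$ and copies of the $S[1]$. Therefore $\mu_{b'}\ge0$, and $t$ is the only possible descent of $b'$ in factor $a$. By Lemma 5.3 it is a descent, so $M_{b'}=M$. Repeating this step produces an infinite downward path in $\mathcal W$, contrary to Lemma 5.3. ∎

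**Corollary 5.5.** *Assume $(*)$. Suppose a tangent cone in Lemma 2.1 is $\Theta\times\mathcal C(\mathcal H)$, with $\Theta$ a convex polyhedral cone, and that $df=l+\mu$ with $l$ linear on $\Theta$. Then (M1) and (M2) hold there.*

*Proof.* If $l(\xi)<0$ for some $\xi\in\Theta$, translation along $\xi$ absorbs the whole cone into $\{df<0\}$, and there is no local minimum. Otherwise $\{df<0\}$ deformation retracts to $\{0\}\times\{\mu<0\}$, and Proposition 5.4 applies. ∎

## 6. The affine step

Suppose that $\mathcal H_J(E)\neq\emptyset$ and that $[H^0(E)]$ involves only $J$-curves. Then each $M_b$ has finite length, and its composition factors are attached simples and skyscraper sheaves off the $J$-curves. Define
$$\ell_J(x)=p_x(M_b)\qquad\text{on the closed chamber of }b\text{ in }\Delta(\mathcal H_J(E)).$$
By (8) and Corollary 4.4 this is well defined. It is nonnegative, and its vertex values have bounded denominators.

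Its zero set is $\Delta(\mathcal H_J(E[-1]))$. Indeed, suppose $p_x(M_b)=0$. Then all composition factors of $M_b$ are attached to walls through $x$. Go up a minimal gallery to the opposite alcove $b'$ around $x$. By Lemma 4.1(1), $M_b\in\mathcal A_{b'}[1]$, so $E\in D_{b'}^{\le-1}$. The converse is clear.

**Proposition 6.1.** *For every generating $E$, the set $\mathcal H_J(E)$ is empty or contractible. If $\mathcal H_J(E[-1])\ne\emptyset$, every local minimum of $\ell_J$ has value $0$.*

*Proof.* Whenever $\ell_J$ is defined, Lemma 5.2(1) and the finite case of Corollary 5.5 show that Lemma 2.1 applies to it. Its zero set is a union of components of $\operatorname{Min}\ell_J$. Using Lemma 2.2(1), we conclude that
$$\operatorname{Sal}(\mathcal H_J(E[-1]))\to\operatorname{Sal}(\mathcal H_J(E))$$
is an equivalence onto a union of components.

If $\mathcal H_J(E)\neq\emptyset$, this applies to $E[k]$ for every $k\ge1$. The complexes $\operatorname{Sal}(\mathcal H_J(E[k]))$ exhaust the Salvetti complex of $\widetilde{\mathcal X}_J$, which is contractible by [PS]. This proves the first assertion. For the second, $\operatorname{Min}\ell_J$ is connected and contains a zero of $\ell_J$. ∎

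**This proves $(*)$ in the affine case.** Let $u$ lie in the face of type $K$ of $g\Sigma_0$, and take $\lambda$ as in Lemma 3.2. For $h\in B_K$, the alcove $ghc_K$ of the localization lies in $\mathcal H^u$ exactly when $ghX_{n\lambda}c_J\in\mathcal H$ for large $n$. By Lemma 3.2, this identifies $\mathcal H^u$ with $\mathcal H_K(g^{-1}E)$.

One more lemma is needed, because support cycles do not see cohomology of dimension zero.

**Lemma 6.2.** *Let $K\subset J$. Suppose that $\mathcal H_K(E)\neq\emptyset$, that $[H^0(E)]$ involves only $K$-curves, and that $\mathcal H_J(E[-1])\ne\emptyset$. Then $\mathcal H_K(E[-1])\neq\emptyset$.*

*Proof.* Otherwise $\ell_K$ attains a positive minimum at a point $x$. We transfer this minimum to $\ell_J$.

Let $R$ be the residue at $x$, and let $b$ be the least element of $\mathcal H_K(E)\cap R$. Translating by $B_K$, assume $b=c_K$, and put $M=M_b$. Since $x$ is a minimum, $[M]$ is orthogonal to the face of $x$, and $\mu_b\ge0$ on $V_R$. Choose finitely many sequences $0\to M_i'\to M\to N_i\to0$ that compute $\mu_b$. Since $b$ is least, for each wall $t$ through $x$ we can choose an attached simple $S_t$ with $\operatorname{Hom}(M,S_t)\ne0$.

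Take $\lambda$ as in Lemma 3.2, and put $x'=x+v+n\lambda$ with $v\in V_J\cap V_K^\perp$ generic. The only hyperplanes through $x'$ are the $K$-hyperplanes through $x$. Let $b'$ be the $J$-alcove that meets $\Sigma_0$, lies in $c_K$, and has $x'$ in its closure.

Given $m$, for large $n$ we have $X_{m\lambda}c_J\le b'\le X_{m'\lambda}c_J$ for some $m'$. By Lemma 3.2, $D_{b'}^{\le0}$ is contained in $D_K^{\le0}$ and, for large $n$, contains any prescribed finite set of its objects. So for large $n$ the objects $M,M_i',N_i,S_t$ lie in $\mathcal A_{b'}$, and the truncation $\tau_K^{\le-1}E$ lies in $D_{b'}^{\le-1}$. Thus $b'\in\mathcal H_J(E)$ and $M_{b'}=M$.

Let $R'$ be the residue at $x'$, so that $V_{R'}=V_R$. Since $p_{x'}(M_i')=0$, we have $M_i'\in D_{R'}$. Hence $\mu_{b'}\ge\mu_b\ge0$.

The function $p(S_t)$ vanishes on the wall $t$, so all composition factors of $S_t$ in $\mathcal A_{b'}$ are attached to that wall. Therefore $b'$ has no descent in $R'$, and it is the least element of $\mathcal H_J(E)\cap R'$. By Lemma 5.1(3), $\mu\ge0$ on the whole normal cone at $x'$.

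Finally, $[M]$ is orthogonal to the face of $x'$. So $x'$ is a local minimum of $\ell_J$ with value $p_x(M)>0$. This contradicts Proposition 6.1. ∎

## 7. Proofs of the theorems

Fix an integer $m\ge1$ and the generating object
$$E=\mathcal O_{C'}\oplus\bigoplus_i\big(\mathcal O_{C_i}\oplus\mathcal O_{C_i}(-1)\big)[m].$$
For $k\ge0$, let $\mathcal U_k\subset\mathcal T$ be the union of the cells $g\times P$ with $g^{-1}E\in D^{\le k}$. These subcomplexes exhaust $\mathcal T$, and $\mathcal U_0$ contains $1\times P$.

For $y=\varrho-\sum t_sa_s\in P$, define a linear function on cycles by
$$\deg_yC_i=\alpha_s(y),\qquad\deg_yC_i'=1+t_s\qquad(i\in s).$$
It vanishes on the $J(y)$-curves and is positive on all the other curves. Its derivative with respect to $y$ in a direction $\xi$ is $(\xi,\cdot)$. Put
$$f_k(g,y)=\deg_y[H^k(g^{-1}E)]\qquad\text{on }\mathcal U_k.$$
This is well defined, because off the $J$-curves the group $G_J$ acts by line bundles. It is nonnegative and affine on cells, and its vertex values have bounded denominators.

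**Lemma 2.1 applies to $f_k$.** Fix $(g,y)\in\mathcal U_k$ and put $J=J(y)$. Split $\Lambda\otimes\mathbb R=V_J\oplus V_J^\perp$. The active constraints $\alpha_s\ge0$, for $s\in J$, involve only the first summand. An active constraint $t_s\ge0$ has $s\notin J$, so it involves only the second. The tangent cone of $P$ is thus the dominant cone of $V_J$ times a convex cone $\Theta\subset V_J^\perp$.

By Lemma 5.2(2), the tangent cone of $\mathcal U_k$ is
$$\Theta\times\mathcal C\big(\mathcal H_J(g^{-1}E[k])\big),$$
and $df_k$ is $\mu$ plus a linear function on $\Theta$. The affine case of Corollary 5.5 gives (M1) and (M2). Hence
$$\operatorname{Min}f_k\simeq\mathcal U_k.\tag{10}$$

**Proof of Theorem A.** Let $k\ge1$. The zero set of $f_k$ is a union of components of $\operatorname{Min}f_k$, and it contains $\mathcal U_{k-1}$.

By Lemma 5.2(2), a point $(g,y)$ lies in $\mathcal U_{k-1}$ exactly when $\mathcal H_{J(y)}(g^{-1}E[k-1])\ne\emptyset$. Suppose a closed cell of $\{f_k=0\}$ meets $\mathcal U_{k-1}$. Let $K$ be the type of its interior, and let $J\supset K$ be the type of a point of the intersection. Lemma 6.2, applied to $g^{-1}E[k]$, shows that the whole cell lies in $\mathcal U_{k-1}$.

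So $\mathcal U_{k-1}$ is a union of components of $\operatorname{Min}f_k$. By (10), $\mathcal U_{k-1}\to\mathcal U_k$ is an equivalence onto a union of components. Since $\mathcal T$ is connected and $\mathcal U_0\ne\emptyset$, the inclusion $\mathcal U_0\to\mathcal T$ is an equivalence. In particular $\operatorname{Min}f_0$ is connected.

Since $J(\varrho)=\emptyset$, a neighbourhood of $(1,\varrho)$ in $\mathcal T$ lies in $1\times P$. There
$$f_0=\deg_yC'=\sum_s|s|\,(1+t_s).$$
So $(1,\varrho)$ is an isolated point of $\operatorname{Min}f_0$, and is therefore its only point. By (4) and (10), $\widetilde{\mathcal X}$ is weakly contractible, hence contractible. A group with a finite-dimensional classifying space is torsion-free. ∎

**Proof of Theorem B.** Suppose $g\mathcal O_{C'}\cong\mathcal O_{C'}$. Choose $m$ so large that $g^{-1}$ carries the other summands of $E$ into $D^{\le-1}$. Then $(g,\varrho)$ is also a local minimum of $f_0$, so it equals $(1,\varrho)$. Hence $g=X_\lambda$ for some $\lambda=\sum\lambda_sa_s$. The bundle $\mathcal O(\lambda)$ has degree $\lambda_s$ on $C_i'$ for $i\in s$. Therefore $\lambda=0$. ∎
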